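\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,cases}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sE}{\mathsf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathscr A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
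\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Global well-posedness of the rotational capillary-gravity water waves with acute contact angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional free-boundary Euler equations with surface tension in a vessel. The free surface meets the wall at two moving contact points, and the friction at these points is the only dissipation. We prove that every small perturbation of a stable equilibrium with acute contact angle generates a unique global solution, which stays close to the equilibrium. The vorticity may be any bounded function which is small in $L^p$ for some $p>12$. It does not decay, and we show that its H\"older norms can grow exponentially. The proof controls the surface by a fractional number of time derivatives, with estimates that use no derivative of the vorticity, and shows that the contact points damp short waves at a uniform rate.
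\end{abstract}

\tableofcontents

\section{Introduction}

We study an ideal incompressible fluid which partly fills a two-dimensional vessel. At time $t$ it occupies a bounded simply connected domain $\Om_t$, enclosed by a free surface $\Ga_t$ and by the wetted part of a fixed smooth curve $\Ga_b$. These curves meet at two moving contact points $p_l,p_r$, with interior angles $\theta_l,\theta_r$. The velocity $u$ and the pressure $P$ solve the following system (WW):
\begin{numcases}{}
\pa_tu+u\cdot\na u=-\na(P+\mathsf gX_2),\qquad \dive u=0\qquad\text{in }\Om_t,\label{euler}\\
P=\sigma\kappa\qquad\text{on }\Ga_t,\label{laplace}\\
\Ga_t\text{ moves with normal velocity }u\cdot n,\qquad u\cdot n=0\quad\text{on }\Ga_b,\label{kin}\\
\beta_cu_i=\sigma(\cos\theta_s-\cos\theta_i)\qquad\text{at }p_i\quad(i=l,r).\label{contact}
\end{numcases}
Here $X_2$ is the height, $\mathsf g\ge0$ is the gravity, $\sigma>0$ is the surface tension, $\kappa$ is the curvature and $n$ is the outer normal. In the law \eqref{contact} of Ren and E \cite{RE}, $u_i$ is the velocity of $p_i$ towards the dry part of the wall, $\beta_c>0$ is a friction coefficient and $\theta_s$ is Young's angle. This is the system of Ming and Wang \cite{MW3}, without their assumption that the vorticity $\om=\pa_1u_2-\pa_2u_1$ vanishes.

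\medskip
We first recall what is known about long times. In a fixed smooth planar domain, the Euler equations are globally well-posed for H\"older vorticity (Wolibner \cite{Wo}) and for bounded vorticity (Yudovich \cite{Yu}). With a free boundary, local well-posedness holds for rotational flows, see for example \cite{Li,CS,SZ}. The global theorems of Wu \cite{Wu}, Germain, Masmoudi and Shatah \cite{GMS}, Ionescu and Pusateri \cite{IP} and Alazard and Delort \cite{AD} concern irrotational flows, and they rest on dispersive decay.

With vorticity, long but finite lifespans have been obtained for constant vorticity \cite{IT,BMM}, for point vortices \cite{Su}, and for small vorticity in three dimensions \cite{GP}. Ding and Zhao \cite{DZ} prove decay for constant vorticity under a damping pressure, on time intervals where the solution is assumed to stay small. General vorticity presents a real obstruction. Hu, Luo and Yao \cite{HLY} and Tu \cite{Tu} construct small data for which $\na\om$ grows double exponentially as long as the solution exists. So the norms of the usual local theory cannot be expected to stay small.

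\medskip
We now state our results informally. An \emph{equilibrium} is a smooth configuration $\Om_*$ at rest: $\sigma\kappa+\mathsf gX_2$ is constant on its surface $\Ga_*$, and both angles equal $\theta_s$. It is \emph{stable} if the second variation of the potential energy at fixed area is positive definite, see \eqref{stable}. For example, a meniscus which is a graph between vertical walls is stable, by convexity of the energy.

\begin{thm}\label{thm1}
Let $\theta_s\in(0,\pi/2)$ and let $\Om_*$ be a stable equilibrium. Suppose that the initial domain is close to $\Om_*$ and has the same area, that the normal velocity of its surface is small, and that \eqref{contact} holds at $t=0$. Let the initial vorticity $\om_0$ be bounded, and small in $L^p$ for some $p>12$. Then {\rm(WW)} has a unique solution for all $t\ge0$. The solution stays close to the equilibrium in the norms in which the data are small, and $\theta_l(t),\theta_r(t)\to\theta_s$ as $t\to\infty$.
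\end{thm}

\begin{thm}\label{thm2}
Let $0<\gamma\le1$.

(1) If in addition $\om_0\in C^{0,\gamma}$, then $u(t)$ is Lipschitz up to the corners for every $t$, and $\|\om(t)\|_{C^{0,\gamma}}\le\exp(Ce^{Ct})$, with $C$ depending on the data.

(2) There are arbitrarily small data as in Theorem \ref{thm1}, with smooth $\om_0$, such that $\|\om(t)\|_{C^{0,\gamma}}\ge ce^{ct}$ for some $c>0$ and all $t\ge0$.
\end{thm}

\begin{rmk}
The precise form of Theorem \ref{thm1} is Theorem \ref{main}. It suffices that the surface and its normal velocity be small in $H^s\times H^{s-3/2}$ for some $s>3$. No sign, symmetry or support condition is imposed on $\om_0$, so vortex patches touching the free surface are allowed. To our knowledge, this is the first global existence theorem for water waves with general vorticity and no dissipation in the bulk.
\end{rmk}

\begin{rmk}
The proof needs small data, $\beta_c>0$ and an acute angle. We do not claim that the surface comes to rest. At an obtuse corner, Yudovich's estimate \eqref{yud} fails even in a fixed domain.
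\end{rmk}

We turn to earlier work on contact points. For irrotational flows, Ming and Wang proved a priori estimates and local well-posedness for (WW) with small angles \cite{MW1,MW2}, and then with all acute angles \cite{MW3}. Their estimates contain a dissipation term at the contact points. Huang, Li and Wang \cite{HLW} treat compressible fluids locally in time, and they remark that their arguments extend \cite{MW3} to rotational incompressible flows. For viscous fluids, Guo and Tice \cite{GT1,GT2} obtained global estimates near equilibrium by using the dissipation in the bulk. Yudovich's theory in fixed domains with corners was developed in \cite{BDT,LMW,DT}.

\medskip
Here are the main ingredients of the proof. We describe the surface by a function $\eta$. As in \cite{MW3,GT1}, we differentiate only in time. The function $\zeta=\eta_t$ satisfies
\begin{equation}\label{model}
M\zeta_{tt}+(G+B)\zeta_t+K\zeta=f,
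\end{equation}
where $M$ is the Neumann--Dirichlet operator, $K$ is of second order, $B$ is the friction, and $G$ describes the transport of waves by the current.

First, the current is not Lipschitz, and a logarithmic loss would destroy a global estimate. We derive \eqref{model} in such a way that the symmetric part of $G$ involves only the motion of the surface.

Second, we estimate $\zeta$ in the energy space with $\al$ H\"older derivatives in time. The quasilinear terms require $\al>1/3$. The force $f$ contains $\na u$, for which we have no H\"older estimate at a fixed point. However, $\na u$ is H\"older continuous along trajectories, in an integral norm, and it is tested only against harmonic fields. Moving such a field along the flow costs little except in a thin boundary layer. This gives $f\in C^\al$ for $\al<1/2$, so the range $1/3<\al<1/2$ is available. Regularity along the trajectories of Yudovich flows goes back to work such as \cite{Gam}.

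Third, a multiplier identity shows that the friction controls the energy of \eqref{model} up to lower-order terms. Rellich identities were used in a similar way by Alazard \cite{Al} for a damping pressure. We bound the lower-order terms by the physical energy. Therefore we need no decay of the long waves, and no condition on the shape of the vessel.

\subsection{Organization of the paper}
Section 2 contains the coordinates and the elliptic estimates. In Section 3 we derive \eqref{model}. Section 4 estimates its coefficients and its force, and proves the energy and multiplier estimates. Section 5 solves \eqref{model} in H\"older spaces. The theorems are proved in Section 6.

\subsection{Notations}
\noindent - We fix $s\in(3,13/4)$ and
\[
\al=\frac{2s-5}3\in\Big(\frac13,\frac12\Big),\qquad p=\frac4{1-2\al}=\frac{12}{13-4s},\qquad\lambda\in\Big(\frac13,\al\Big).
\]
- $I=(0,1)$ and $B^m=B^m_{2,\infty}(I)$, so that $H^m\subset B^m\subset H^{m'}$ for $m'<m$. A subscript $*$ on these spaces means zero mean. For $0<m\le1/2$, $H_*^{-m}$ is the dual of $H^m(I)/\R$. For $-1/2\le m\le1$ the spaces $H^m_*$ are described by cosine series, so they interpolate as usual.

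\noindent - We set
\[
\sH=H_*^{-1/2},\qquad \sV=H^1_*,\qquad \sZ=H_*^{1+3\lambda/2}\subset C^1(\bar I),\qquad \sD=H_*^{5/2},\qquad \sF=\sH'\oplus\R\delta_{x=0}\oplus\R\delta_{x=1}\subset\sV',
\]
where $\sH'=H^{1/2}(I)/\R$. A bilinear form $K$ is identified with the operator $\zeta\mapsto K(\zeta,\cdot)$.

\noindent - $\sE_0=\sV\times\sH$, $\sE_1=\sD\times\sV$ and $\sE_\al=(\sE_0,\sE_1)_{\al,\infty}=B_*^{s-3/2}\times B_*^{s-3}$. We use the norm
\[
\|e\|_{\sE_\al}=\sup_{0<h\le1}h^{-\al}\inf_{e'\in\sE_1}\big(\|e-e'\|_{\sE_0}+h\|e'\|_{\sE_1}\big).
\]
- $C^\al\sV$ means $C^\al([0,T];\sV)$, and so on. H\"older quotients are taken over $|t-t'|\le1$. The space $\Sigma_T$ is defined by
\[
\|\eta\|_{\Sigma_T}=\|\eta\|_{C^\al\sD}+\|\eta_t\|_{C^\al\sV}+\|\eta_{tt}\|_{C^\al\sH}.
\]
Comparing $(\eta_t,\eta_{tt})$ with a difference quotient of $(\eta,\eta_t)$ gives, for $T\ge2$,
\begin{equation}\label{trace}
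\|\eta_t(t)\|_{\sZ}+\|\eta_{tt}(t)\|_{L^2}\lesssim\|(\eta_t,\eta_{tt})(t)\|_{\sE_\al}\lesssim\|\eta\|_{\Sigma_T}.
\end{equation}
By interpolation, $(\eta_t,\eta_{tt})$ is continuous with values in $\sZ\times L^2$.

\noindent - $\na^\perp=(-\pa_2,\pa_1)$, $a\wedge c=a_1c_2-a_2c_1$ and $D_t=\pa_t+u\cdot\na$. A bilinear expression with constant coefficients is written $a*c$. We put
\[
\{a,c\}=a\cdot\na c-a\dive c.
\]
- A field $a\in L^2$ with $\dive a\in L^2$ is \emph{tangent} if $a\cdot n=0$ weakly on the whole boundary.

\noindent - The constants in $C$, $\lesssim$ and $O(\cdot)$ depend on $\Om_*$, $s$, $\lambda$ and the physical parameters, but not on $T$. Constants which may depend on $T$ are written $C_T$.

\section{Preliminaries}

\subsection{Surfaces and domains}
Choose a smooth function $x$ near $\overline{\Ga_*}$ which increases from $0$ to $1$ along $\Ga_*$, with nonzero derivative. We require that $x$ near $p_l$, and $1-x$ near $p_r$, be the signed distance to the wall. Let $\mu=\na^\perp x$, the contact points being labelled so that $\mu$ points out of the fluid. Let $y$ be the time along the flow of $\mu$, counted from $\Ga_*$. Then $(x,y)\in\bar I\times[-y_0,y_0]$ are area-preserving coordinates. The wall is given by $x=0,1$, and $y$ is arclength on it. We fix a cut-off $\vartheta(y)$, supported in $|y|<y_0$ and equal to $1$ near $0$.

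For small $\eta\in\sD$, let $\Ga_\eta=\{y=\eta(x)\}$ and let $\Om_\eta$ be the domain beneath it. It has the same area as $\Om_*$. Its potential energy is
\[
\cP(\eta)=\sigma|\Ga_\eta|-\sigma\cos\theta_s\,\big(\eta(0)+\eta(1)\big)+\mathsf g\int_{\Om_\eta}X_2\,dX+\text{const},\qquad\cP(0)=0.
\]
The first and second variations are
\begin{align}
\cP'(\eta)\chi&=\int_I(\sigma\kappa+\mathsf gX_2)\chi\,dx+\sigma(\cos\theta_l-\cos\theta_s)\chi(0)+\sigma(\cos\theta_r-\cos\theta_s)\chi(1),\label{P1}\\
\cP''(\eta)(\zeta,\chi)&=\int_I\big(\fa\,\zeta_x\chi_x+\fa_1(\zeta\chi)_x+\fa_2\zeta\chi\big)dx,\label{P2}
\end{align}
where $\fa>0$, $\fa_1$ and $\fa_2$ are smooth functions of $(x,\eta,\eta_x)$. We have $\cP'(0)=0$ on $\sV$, and stability means that
\begin{equation}\label{stable}
\cP''(0)(\chi,\chi)\ge c\|\chi\|_{\sV}^2\qquad\text{for all }\chi\in\sV.
\end{equation}
The map $\cP':\sD\to\sF$ is smooth near $0$. By \eqref{stable} and regularity for ordinary differential equations, $\cP''(0):\sD\to\sF$ is an isomorphism.

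We extend a function on $I$ across the endpoints by a finite sum of dilated reflections and a cut-off, apply $e^{y\langle D_x\rangle}$, and multiply by $\vartheta(y)$. This defines an extension operator
\[
\cE:H_*^m\to H^{m+1/2}(\Om_*),\qquad-1/2\le m\le3.
\]
Define $\Phi:\Om_*\to\Om_\eta$ by $\Phi(x,y)=(x,y+\cE\eta)$ in the chart and by the identity elsewhere. In Cartesian coordinates, set $J=\det D\Phi$ and $A=JD\Phi^{-1}D\Phi^{-T}$. Then $\Phi\in H^3$ and $A\in H^2$ depend smoothly on $\eta\in\sD$.

Functions on $\Om_\eta$, and Cartesian components of vector fields, are identified with their compositions with $\Phi$. Differences in time are taken after this identification, and a dot denotes the corresponding time derivative. The symbol $\na$ refers to $\Om_\eta$, and $\na_*$ refers to $\Om_*$. Integrals with no indicated domain are over $\Om_\eta$.

A field $a$ \emph{has flux} $\chi$ if $a\cdot n\,ds=\chi\,dx$ on $\Ga_\eta$ and $a\cdot n=0$ on $\Ga_b$. The variation of $\Phi$ in the direction $\zeta$ is the field
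\[
Y_\zeta=(\cE\zeta)\,\mu,
\]
which has flux $\zeta$. For $\chi\in\sH$, let $S\chi=\na\varphi_\chi$ be the harmonic gradient with flux $\chi$, and let $M$ be the associated form:
\begin{equation}\label{defS}
\int S\chi\cdot\na\phi=\langle\chi,\phi|_{\Ga_\eta}\rangle\quad(\phi\in H^1),\qquad M(\zeta,\chi)=\int S\zeta\cdot S\chi.
\end{equation}
Thus $M\zeta=\varphi_\zeta|_{\Ga_\eta}$ modulo constants.

\subsection{Elliptic systems}
In the following lemmas $\eta$ is small in $\sD$, and all estimates are uniform in $\eta$.

\begin{lem}\label{elliptic}
(1) Solutions of $\Delta\varphi=g$ in $\Om_\eta$ have the following regularity, with the corresponding estimates.
\begin{itemize}
\item[-] If $j=0,1$, $g\in H^j$ and the Neumann data are in $H^{j+1/2}$ on each side, then $\na\varphi\in H^{j+1}$.
\item[-] If $g\in L^2$, $\varphi|_{\Ga_\eta}\in H^{3/2}$ and $\pa_n\varphi|_{\Ga_b}=0$, then $\varphi\in H^2$.
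\item[-] If $g\in L^q$ with $2\le q\le p$, and $\varphi=0$ on the boundary, then $\varphi\in W^{2,q}$.
\end{itemize}

(2) For $-1/2\le m\le3/2$, the operator $S:H^m_*\to H^{m+1/2}$ is bounded and depends smoothly on $\eta\in\sD$. For $|m|\le1/2$ it depends smoothly on $\eta\in\sZ$.

(3) $M$ is coercive on $\sH$, and it is an isomorphism from $B_*^{s-3}$ onto $B^{s-2}/\R$.

(4) Let $a=a_1+a_2$, where $a_1\in H^1$ and $a_2$ is tangent. The orthogonal projection of $a$ on gradients is bounded in $H^1$ by $C(\|a_1\|_{H^1}+\|\dive a_2\|_{L^2})$. The field $a$ itself is bounded in $H^1$ by this quantity plus $C\|\curl a\|_{L^2}$.
\end{lem}

\begin{proof}
For $\eta=0$, (1) is the classical theory of corner domains \cite{Gr,Da}, see also \cite[Propositions 2.1 and 2.2]{MW3}. The first singular exponent is $\pi/\theta_s>2$ for the Neumann and Dirichlet problems, and $\pi/(2\theta_s)>1$ for the mixed problem. For general $\eta$ the operator becomes $\dive_*(A\na_*\cdot)$. The matrix $A-\mathrm{Id}$ is small in $H^2$, and $H^2$ multiplies $H^1$, $H^2$ and $W^{1,q}$. So (1) follows by a Neumann series.

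The same series gives (2) for $m=-1/2,1/2,3/2$, and we interpolate. For the last assertion of (2), note that $\eta\in\sZ$ controls $D\Phi$ in $H^{1/2+3\lambda/2}$, which multiplies $L^2$ and $H^1$.

The trace theorem gives the coercivity of $M$. By (1), $M:H_*^{1/2}\to H^{3/2}/\R$ is also an isomorphism, and (3) follows by interpolation. For (4), write $a=\na\varphi+\na^\perp\psi$ with $\psi\in H_0^1$. Then $\Delta\varphi=\dive a$, $\pa_n\varphi=a_1\cdot n$ and $\Delta\psi=\curl a$, so (1) applies.
\end{proof}

The next lemma is a version of the estimates in \cite{Yu,LMW,DT} for surfaces of class $H^{5/2}$.

\begin{lem}\label{yudlem}
Let $\Delta\psi=\om\in L^\infty$ with $\psi\in H_0^1(\Om_\eta)$, and let $\rho$ be the distance to the corners. Then
\begin{equation}\label{yud}
|\psi|\le C\rho^2\|\om\|_{L^\infty},\qquad\|\psi\|_{W^{2,q}}\le Cq\|\om\|_{L^\infty}\quad(2\le q<\infty).
\end{equation}
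\end{lem}

\begin{proof}
Let $\|\om\|_{L^\infty}=1$, so that $\psi$ is bounded. Near a corner, in polar coordinates, $\Om_\eta$ lies in a sector $|\theta|\le\theta_0<\pi/4$. Take $\theta_0<\theta_1<\pi/4$. The function $\rho^2(\cos2\theta-\cos2\theta_1)$ is at least $c\rho^2$ in the sector, and its Laplacian is $-4\cos2\theta_1<0$. The maximum principle gives the first bound.

Now work on $\Om_*$. We rescale each dyadic region $\rho\simeq2^{-j}$ to unit size, multiply $\psi$ by $4^j$, and flatten the sides by smooth maps. We obtain equations $\dive(A\na\psi)=g$ on discs and half-discs. Here $\psi$ and $g$ are bounded, and $A$ is elliptic and bounded in $H^2$, uniformly in $j$. Hence $\psi$ is locally bounded in $W^{2,4}$. Its tangential derivative vanishes on the flat boundary and satisfies
\[
\dive(A\na\pa_1\psi)=\dive(ge_1-\pa_1A\,\na\psi).
\]
The field on the right is bounded in $L^\infty+H^1\subset BMO$. For a divergence-form equation with H\"older coefficients and zero Dirichlet data, a field in $BMO$ on the right gives a gradient locally in $BMO$, up to the boundary \cite{Ca,Ac}. By the John--Nirenberg inequality, $\|\na\pa_1\psi\|_{L^q}\le Cq$ locally, and the equation gives the same bound for $\pa_2^2\psi$. We scale back and sum over $j$. Passing to $\Om_\eta$ preserves the bound, since $\|\na_*^2\Phi\|_{L^q}\le Cq$.
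\end{proof}

\begin{lem}\label{tangent}
(1) We have
\[
\dive\{a,c\}=\pa_ia_j\,\pa_jc_i-\dive a\dive c,\qquad\{a,c\}-\{c,a\}=\na^\perp(a\wedge c).
\]
If $a\in H^1$ and $c\in W^{1,4}$ are tangent, then $\{a,c\}-\{c,a\}$ is orthogonal to all gradients.

(2) There is a pointwise bilinear map $\Lambda$, with coefficients in $H^1$ depending smoothly on $\eta\in\sD$, such that $\{a,c\}-\Lambda(a,c)$ is tangent whenever $a,c\in W^{1,4}$ are tangent.
\end{lem}

\begin{proof}
The identities are direct computations. For tangent fields $a\wedge c\in H_0^1$, which gives the orthogonality.

For (2), cover $\overline{\Om_*}$ by smooth charts in which the sides are coordinate lines. In each chart, the coordinate derivative of a tangent field along a tangent field is tangent. A partition of unity gives a smooth connection with the same property. Its image under $\Phi$ has the form $a\cdot\na c-\Lambda(a,c)$, where $\Lambda$ is affine in $\na_*^2\Phi$. This proves (2) for images of smooth tangent fields. These are dense among the tangent fields in $W^{1,4}$, and the formula for the divergence allows us to pass to the limit.
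\end{proof}

\section{Reformulation of the problem}

In Sections 3--5 we are given $T\ge2$, $\eta\in\Sigma_T$ and $\om_0\in L^\infty(\Om_*)$. We write $\Om_t=\Om_{\eta(t)}$, and we assume that
\begin{equation}\label{eps}
\ve=\|\eta\|_{\Sigma_T}+\|\om_0\|_{L^p}
\end{equation}
is small, depending on $T$.

\subsection{The flow beneath a given surface}
A divergence-free field with vorticity $\om$ satisfies \eqref{kin} exactly when
\begin{equation}\label{BS}
u=v+w,\qquad v=S\eta_t,\qquad w=\na^\perp\psi,\qquad\Delta\psi=\om,\quad\psi\in H_0^1(\Om_t).
\end{equation}
We introduce
\[
W=Y_{\eta_t},\qquad b=u-W,\qquad\hat b=D\Phi^{-1}b,\qquad U=JD\Phi^{-1}u=A\na_*\varphi_{\eta_t}+\na_*^\perp\psi.
\]
The field $W$ is the velocity of the map $\Phi$. The relative velocity $b$ is tangent, $\dive b=-\dive W$, and $D_tg=\dot g+b\cdot\na g$. The field $U$ is divergence-free on $\Om_*$ and has flux $\eta_t$.

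If $\om$ is bounded, Lemmas \ref{elliptic} and \ref{yudlem} show that $u$, $U$ and $\hat b$ are $O(q)$ in $W^{1,q}$ as $q\to\infty$. So $\hat b$ is log-Lipschitz. It has a flow $\cX_{t,t'}$ on $\overline{\Om_*}$, which preserves the interior and each side. The corresponding map $\Om_{t'}\to\Om_t$ preserves area. Suppose that $g$ and the distribution $D_tg$ belong to $L^\infty L^2$. Then mollification in the interior and the commutator lemma of \cite{DL} give
\begin{equation}\label{DL}
g(t)\circ\cX_{t,t'}-g(t')=\int_{t'}^t(D_tg)(\tau)\circ\cX_{\tau,t'}\,d\tau.
\end{equation}

\begin{lem}\label{flow}
There is a unique bounded solution of $D_t\om=0$, $\om(0)=\om_0$, with $u$ given by \eqref{BS}. Its norms in $L^q(\Om_t)$ are constant.

For two such pairs $(\eta^i,\om^i)$, $i=0,1$, set $\zeta=\eta^1-\eta^0$, and define $\Upsilon\in H_0^1(\Om_*)$ by $\Delta_*\Upsilon=J^1\om^1-J^0\om^0$. Then for all $q\ge4$,
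\begin{align}
\|U^1-U^0\|_{L^2}+\|\hat b^1-\hat b^0\|_{L^2}&\le C\big(\|(\zeta,\zeta_t)\|_{\sE_0}+\|\na_*\Upsilon\|_{L^2}\big),\label{diffU}\\
\frac d{dt}\|\na_*\Upsilon\|_{L^2}^2&\le Cq\|\na_*\Upsilon\|_{L^2}^{2-2/q}+C\|(\zeta,\zeta_t)\|_{\sE_0}^2,\label{diffom}
\end{align}
where $C$ also depends on $\|\om^i\|_{L^\infty}$.
\end{lem}

\begin{proof}
We follow Yudovich \cite{Yu}. On $\Om_*$ the equation reads $\pa_t(J\om)+\dive_*(J\om\hat b)=0$. Consider the functions $\bar\om$ with $|\bar\om|\le\|\om_0\|_{L^\infty}$ for which $J\bar\om$ is Lipschitz in time in $H^{-1}$, with a suitably large constant. They form a compact convex subset of $C([0,T];H^{-1})$. Transporting $\om_0$ by the velocity associated with $\bar\om$ maps this set into itself. The map is continuous, since flows of uniformly log-Lipschitz fields converge when the fields converge uniformly. Schauder's theorem gives a solution.

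Subtracting the variational problems for the potentials and for the stream functions gives \eqref{diffU}. Here we use that their gradients are bounded, and that $\|A^1-A^0\|_{L^2}\lesssim\|\zeta\|_{\sV}$. Next,
\[
\frac12\frac d{dt}\|\na_*\Upsilon\|^2_{L^2}=-\int_{\Om_*}\big(\Delta_*\Upsilon\,\hat b^1+J^0\om^0(\hat b^1-\hat b^0)\big)\cdot\na_*\Upsilon.
\]
The field $\hat b^1$ is tangent and $\Upsilon=0$ on the boundary. So an integration by parts bounds the first term by $C\int_{\Om_*}|\na_*\hat b^1||\na_*\Upsilon|^2$. As $\na_*\Upsilon$ is bounded, H\"older's inequality gives \eqref{diffom}. Optimizing in $q$ gives an Osgood inequality, and hence uniqueness.
\end{proof}

From now on $u$ is the velocity given by this lemma. The constants in the rest of Sections 3--5 do not depend on $\|\om_0\|_{L^\infty}$.

\subsection{The equation of the surface}
We call a \emph{state} a small element $(\eta,\eta_1,\eta_2,U)$ of $\sD\times\sZ\times L^2_*\times W^{1,p}(\Om_*)$ such that $U$ is divergence-free with flux $\eta_1$. This constraint is linear. For a state we put $u=J^{-1}D\Phi\,U$, $W=Y_{\eta_1}$, $b=u-W$ and
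\begin{equation}\label{defQ}
Q=\{u,W\}+b\cdot\na u,\qquad\cN(\chi)=\int(S\eta_2+Q)\cdot S\chi.
\end{equation}
Let $\na\pi$ be the projection of $Q$ on gradients, so that $\cN=M\eta_2+\pi|_{\Ga_\eta}$. The field $Q-\{b,b\}$ is a sum of terms $u*\na W$ and $W*\na W$, which belong to $H^1$. Lemma \ref{tangent} and Lemma \ref{elliptic}(4) therefore give
\begin{equation}\label{pi}
\|\na\pi\|_{H^1}\lesssim\big(\|\eta_1\|_{\sZ}+\|U\|_{W^{1,p}}\big)^2.
\end{equation}
Along the flow, these quantities are evaluated at the state $(\eta,\eta_t,\eta_{tt},U)$.

\begin{lem}\label{accel}
We have
\begin{equation}\label{Dtu}
D_tu=S\eta_{tt}+\na\pi,\qquad J^{-1}D\Phi\,U_t=S\eta_{tt}+r\quad\text{with}\quad r=\na\pi-Q.
\end{equation}
Moreover, uniformly in time,
\[
\|u\|_{W^{1,p}}+\|v\|_{H^2}+\|W\|_{H^2\cap W^{1,\infty}}+\|(U_t,\dot u,\dot W)\|_{L^4}\lesssim\ve,\qquad\|D_t\na w\|_{L^2}\lesssim\ve^2.
\]
\end{lem}

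\begin{proof}
The bounds for $u$, $v$, $W$ and $\dot W$ follow from \eqref{trace} and Lemma \ref{elliptic}. The function $\dive_*(A\na_*\psi)=J\om$ is Lipschitz in time in $H^{-1}$. Hence $\|\dot\psi\|_{H_0^1}\lesssim\ve^2$ and $U_t\in L^\infty L^2$. The field $J^{-1}D\Phi\,U_t$ is divergence-free with flux $\eta_{tt}$. So it equals $S\eta_{tt}+r$, with $r$ orthogonal to gradients. Differentiating $u=J^{-1}D\Phi\,U$ gives
\[
\dot u=S\eta_{tt}+r+\{u,W\},\qquad D_tu=S\eta_{tt}+r+Q.
\]
Since $\curl D_tu=D_t\om=0$, the field $D_tu$ is a gradient. This proves \eqref{Dtu}. The bounds in $L^4$ follow, because $S$ maps $L^2_*$ into $H^{1/2}\subset L^4$.

In the same way $\dot w=\na^\perp\dot\psi+\{w,W\}$, so
\[
D_tw=\big[\{w,W\}+\Lambda(b,w)\big]+\big[\na^\perp\dot\psi+\{b,w\}-\Lambda(b,w)\big].
\]
The first bracket is in $H^1$ and the second is tangent. Also $\curl D_tw=D_t\om+\na u*\na w=\na u*\na w$. Lemma \ref{elliptic}(4) gives $\|D_tw\|_{H^1}\lesssim\ve^2$. Finally, $D_t\na w=\na D_tw+\na u*\na w$.
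\end{proof}

By \eqref{Dtu}, equation \eqref{euler} holds with $P+\mathsf gX_2=-\varphi_{\eta_{tt}}-\pi$, up to a function of time. The field $b$ vanishes at the corners, so $u_l$ and $u_r$ are the endpoint values of $\eta_t$. Set
\[
B(\zeta,\chi)=\beta_c\big(\zeta(0)\chi(0)+\zeta(1)\chi(1)\big).
\]
In view of \eqref{P1}, the remaining conditions \eqref{laplace} and \eqref{contact} are equivalent to
\begin{equation}\label{surface}
\cN+\cP'(\eta)+B\eta_t=0\qquad\text{in }\sV'.
\end{equation}
Indeed, the component of \eqref{surface} in $\sH'$ is \eqref{laplace} modulo constants, and the Dirac masses give \eqref{contact}. Since $\cN(\eta_t)=\int D_tu\cdot u$, testing \eqref{surface} with $\eta_t$ gives
\begin{equation}\label{phys}
\frac d{dt}\Big(\frac12M(\eta_t,\eta_t)+\frac12\int|w|^2+\cP(\eta)\Big)+B(\eta_t,\eta_t)=0.
\end{equation}
By \eqref{stable}, $\cP(\eta)\simeq\|\eta\|_{\sV}^2$ when $\eta$ is small in $\sD$.

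\subsection{The linearized equation}
For a state, define
\begin{equation}\label{defG}
G(\zeta,\chi)=2\int(b\cdot\na S\zeta)\cdot S\chi,\qquad N(\zeta,\chi)=\int(b\cdot\na S\zeta)\cdot(b\cdot\na S\chi),\qquad K=\cP''(\eta)-N.
\end{equation}
Since $b$ is tangent,
\begin{equation}\label{skew}
G(\zeta,\chi)+G(\chi,\zeta)=2\int\dive W\,S\zeta\cdot S\chi.
\end{equation}
In particular, $G$ is bounded on both $\sV\times\sH$ and $\sH\times\sV$.

The map from states to $Q\in L^2$ is smooth. Let $\delta$ denote the derivative in a direction $(\zeta,\zeta_1,\zeta_2,\delta U)$ of the space of states. Write
\[
Y=Y_\zeta,\qquad Y_1=Y_{\zeta_1},\qquad\xi=S\zeta,\qquad z=S\zeta_1,\qquad J^{-1}D\Phi\,\delta U=z+r.
\]
Then $r$ is tangent and divergence-free. A \emph{remainder} is a finite sum of fields of the following types.
\begin{itemize}
\item[(R1)] $\na W*z$, \ $\na W*Y_1$, \ $\na Y*S\eta_2$.
\item[(R2)] $r*\na u$, \ $r*\na W$, \ $\na Y*\na\pi$.
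\item[(R3)] Trilinear expressions in $a_1,a_2,a_3$, where $a_1$ and $a_2$ are $u$ or $W$, and $a_3$ is $Y$ or $\xi$. No factor is differentiated twice. Either the coefficient is a smooth function of $X$ and at most two factors are differentiated, or the coefficient is $\Lambda$ and at most one factor is differentiated.
\item[(R4)] $\na\Lambda*a_1*a_2*a_3$, with $a_i$ as in (R3).
\end{itemize}
We have $\|Y\|_{W^{1,4}}+\|\xi\|_{W^{1,4}}\lesssim\|\zeta\|_{\sV}$. So for a state of size $O(\ve)$, every remainder $R$ satisfies
\begin{equation}\label{Rbound}
\|R\|_{L^2}\lesssim\ve\|(\zeta,\zeta_1)\|_{\sE_0}+\big\||r|\,(|\na u|+|\na W|)\big\|_{L^2}.
\end{equation}

\begin{prop}\label{linear}
There are remainders $R_0$ and $R$ such that, for fixed $\phi\in H^2(\Om_*)$ and $\chi\in\sV$,
\begin{align}
\delta\int Q\cdot\na\phi&=-\int(2z+b\cdot\na\xi)\cdot(b\cdot\na\na\phi)+\int R_0\cdot\na\phi,\label{linQ}\\
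\delta\cN(\chi)&=M(\zeta_2,\chi)+G(\zeta_1,\chi)-N(\zeta,\chi)+\int R\cdot S\chi.\label{linN}
\end{align}
\end{prop}

\begin{proof}
Write $\equiv$ for equality modulo remainders and fields orthogonal to gradients. We have $\delta\pa_jg=\pa_j\delta g-\pa_jY\cdot\na g$ and $\delta J=J\dive Y$. Hence
\[
\delta\int Q\cdot\na\phi=\int(\delta Q-\{Q,Y\})\cdot\na\phi,
\]
and $\{Q,Y\}$ is of type (R3). Since $\dive\mu=0$, we have $\{W,Y\}=(\cE\eta_1)(\cE\zeta)\,\mu\cdot\na\mu$, which contains no derivative of $W$ or $Y$. Direct differentiation gives
\[
\delta u=z+r+\{u,Y\},\qquad\delta W=Y_1+\{W,Y\},\qquad\delta b=z-Y_1+r+\{b,Y\}.
\]
Therefore
\begin{align*}
\delta Q&\equiv\{\delta u,W\}+\{u,\delta W\}+\delta b\cdot\na u+b\cdot\na\delta u\\
&\equiv\{u,Y_1\}+\{z-Y_1,u\}+b\cdot\na z+\{b,r\}+b\cdot\na\{b,Y\}.
\end{align*}
We treat these terms with Lemma \ref{tangent}. The fields $W$ and $Y_1$ are parallel, so $\{W,Y_1\}=\{Y_1,W\}\equiv0$. Thus $\{u,Y_1\}\equiv\{b,Y_1\}$. The fields $z-Y_1$ and $r$ are tangent, so
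\[
\{z-Y_1,u\}\equiv\{z-Y_1,b\}\equiv\{b,z-Y_1\}=b\cdot\na z-\{b,Y_1\},\qquad\{b,r\}\equiv\{r,b\}\equiv0.
\]
The two terms $\{b,Y_1\}$ cancel.

For the last term, the field $c=\xi-Y\in H^2$ is tangent, and hence so is $a=\{b,c\}-\Lambda(b,c)\in H^1$. We have $\{b,Y\}=b\cdot\na\xi-a-\Lambda(b,c)$ and $b\cdot\na\Lambda(b,c)\equiv0$. Moreover
\[
b\cdot\na a=\{b,a\}+b\dive a\equiv\{a,b\}+b\dive a\equiv0,
\]
because $\dive a=\na b*\na c-\dive\Lambda(b,c)$. Altogether,
\[
\delta Q\equiv b\cdot\na(2z+b\cdot\na\xi).
\]
An integration by parts, with $\dive b=-\dive W$, gives \eqref{linQ}.

For \eqref{linN}, write $\cN(\chi)=\langle\eta_2,\varphi_\chi\rangle+\int Q\cdot\na\varphi_\chi$. By \eqref{linQ} and \eqref{skew}, it remains to consider the variation of $\varphi_\chi$. Differentiating \eqref{defS} shows that it contributes
\[
\int(S\eta_2+\na\pi)\cdot\na\delta\varphi_\chi=\int\big(\na Y+\na Y^T-\dive Y\,\mathrm{Id}\big)(S\eta_2+\na\pi)\cdot S\chi,
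\]
which is of types (R1) and (R2).
\end{proof}

These formulas contain no derivative of $r$. They hold in the sense of distributions for the time derivative along the flow. In that case
\[
Y=W,\qquad Y_1=Y_{\eta_{tt}},\qquad\xi=v,\qquad z=S\eta_{tt},\qquad r=\na\pi-Q,
\]
and $M\zeta_{tt}$ is understood as $(M\zeta_t)_t-\dot M\zeta_t$. To see this, mollify $(\eta,U)$ in time. This gives a smooth curve of states, to which the proposition applies. The mollified states converge, and the mollified $U_t$ converges in $L^4$, boundedly and for almost every $t$. So we can pass to the limit.

Define $f(\chi)=-\int R\cdot S\chi$ for this choice of $R$. We have proved that, with $\zeta=\eta_t$,
\begin{equation}\label{key}
\pa_t\big(\cN+\cP'(\eta)+B\eta_t\big)=M\zeta_{tt}+(G+B)\zeta_t+K\zeta-f.
\end{equation}

\section{Lower-order energy estimates}

\subsection{Estimates for the force and the coefficients}
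We measure regularity along trajectories in the space $\cA$ with norm
\[
\|g\|_{\cA}=\sup_t\|g(t)\|_{L^p}+\sup_{0<|t-t'|\le1}\frac{\|g(t)\circ\cX_{t,t'}-g(t')\|_{L^{1/\al}}}{|t-t'|^\al}.
\]
Note that $2<1/\al<3$.

\begin{lem}\label{advected}
(1) If $R=g_1*g_2$ with $g_1,g_2\in\cA$, then the functional $\chi\mapsto\int R\cdot S\chi$ belongs to $C^\al\sH'$, with norm $\lesssim\|g_1\|_{\cA}\|g_2\|_{\cA}$. If $R\in C^\al L^2$, the same holds with norm $\lesssim\|R\|_{C^\al L^2}$.

(2) $L^\infty H^1\cap C^\al L^{1/\al}$ embeds in $\cA$. Multiplication by functions in $C^\al([0,T]\times\overline{\Om_*})$ is bounded on $\cA$.

(3) The fields $u,v,W$ are $O(\ve)$ in $C^\al([0,T]\times\overline{\Om_*})$. The fields $\na u,\na v,\na W,\na\pi,r$ are $O(\ve)$ in $\cA$.
\end{lem}

\begin{proof}
Let $h=|t-t'|\le1$ and $\cX=\cX_{t,t'}$. Since $|\hat b|\le1$, the flow moves points by at most $h$.

(1) The field $S(t)\chi$ is Lipschitz in time in $L^2$, and $J$ is Lipschitz in time in $L^\infty$. This proves the second statement. For the first, H\"older's inequality gives
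\[
\|R(t')\|_{L^{p/2}}+h^{-\al}\|R(t)\circ\cX-R(t')\|_{L^2}\lesssim\|g_1\|_{\cA}\|g_2\|_{\cA}.
\]
We change variables in the integral at time $t$ by the area-preserving flow. It then suffices to show that $\xi=S(t')\chi$ satisfies
\begin{equation}\label{layer}
\|\xi\circ\cX-\xi\|_{L^m}\lesssim h^\al\|\xi\|_{L^2},\qquad\frac1m=1-\frac2p=\frac12+\al.
\end{equation}
Let $d$ be the distance to $\pa\Om_*$. The components of $\xi$ are harmonic in $\Om_{t'}$, so $\|d\,\na_*\xi\|_{L^2}\lesssim\|\xi\|_{L^2}$. The set $\{d<2h\}$ contributes at most
\[
C\|\xi\|_{L^m(d<3h)}\lesssim h^\al\|\xi\|_{L^2}.
\]
On its complement we integrate along the flow, and we get at most
\[
Ch\|\na_*\xi\|_{L^m(d>h)}\le Ch\|d^{-1}\|_{L^{1/\al}(d>h)}\|d\,\na_*\xi\|_{L^2}\lesssim h^\al\|\xi\|_{L^2}.
\]
This proves \eqref{layer}.

(2) For $g\in H^1$, the difference $g\circ\cX-g$ is $O(h\|g\|_{H^1})$ in $L^2$ and $O(\|g\|_{H^1})$ in $L^6$. So it is $O(h^{1/2}\|g\|_{H^1})$ in $L^3$. This gives the embedding. The statement on products is immediate.

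(3) The fields $v$ and $W$ are $O(\ve)$ in $C^\al H^{3/2}\cap L^\infty H^2$, and $H^{3/2}\subset W^{1,4}$. This proves the claims for $v$, $W$ and their gradients. The claim for $u$ follows from Lemma \ref{accel} and the inequality $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^4}\|g\|_{W^{1,4}}$. By \eqref{DL} and Lemma \ref{accel}, $\na w(t)\circ\cX-\na w(t')$ is $O(\ve h)$ in $L^2$. It is $O(\ve)$ in $L^6$, and hence $O(\ve h^{1/2})$ in $L^3$. Thus $\na u$ and $Q$ are $O(\ve)$ in $\cA$.

It remains to treat $\na\pi$. By \eqref{linQ} and \eqref{Rbound}, for fixed $\phi\in H^2$,
\[
\Big|\frac d{dt}\int_{\Om_*}A\na_*\pi\cdot\na_*\phi\Big|\lesssim\ve^2\|\na_*\phi\|_{H^1}.
\]
Integrate from $t'$ to $t$ and choose $\phi=\pi(t)-\pi(t')$. By \eqref{pi} and $\|\dot A\|_{L^\infty}\lesssim\ve$, we find $\|\na_*\phi\|_{L^2}^2\lesssim\ve^4h$. The Gagliardo--Nirenberg inequality gives
\[
\|\na_*\phi\|_{L^{1/\al}}\lesssim\|\na_*\phi\|_{L^2}^{2\al}\|\na_*\phi\|_{H^1}^{1-2\al}\lesssim\ve^2h^\al.
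\]
By (2), $\na\pi$ is $O(\ve^2)$ in $\cA$. The claim for $r=\na\pi-Q$ follows.
\end{proof}

\begin{prop}\label{coeff}
We have
\begin{equation}\label{force}
\|f\|_{C^\al\sH'}\lesssim\ve^2.
\end{equation}
The forms $M$ and $K$ are symmetric, and they are coercive on $\sH$ and $\sV$ respectively. Moreover
\begin{equation}\label{H1}
\|\dot M\|_{\sH\to\sH'}+\|G\|_{\sV\to\sH'}+\|\dot G\|_{\sV\to\sH'}+\|\dot K\|_{\sV\to\sV'}\lesssim\ve,\qquad|G(\chi,\chi)|\lesssim\ve\|\chi\|_{\sH}^2.
\end{equation}
Finally, $\|K-\cP''(0)\|_{\sD\to\sF}\lesssim\ve$, and for $|t-t'|\le1$,
\begin{align}
\|(K(t)-K(t'))\zeta\|_{\sF}&\lesssim\ve\big(|t-t'|\,\|\zeta\|_{\sD}+|t-t'|^\al\|\zeta\|_{\sZ}\big),\label{tame}\\
|N(\zeta,\chi)|&\lesssim\ve\|\zeta\|_{\sV}\|\chi\|_{L^2}.\label{Nbound}
\end{align}
\end{prop}

\begin{proof}
We have $\na W\in L^\infty L^\infty\cap C^\al L^4$, while $S\eta_{tt}$ and $Y_{\eta_{tt}}$ belong to $C^\al L^2\cap L^\infty L^4$. So the terms (R1) are in $C^\al L^2$. So are the terms (R4), since $\Lambda\in C^\al H^1$. By Lemma \ref{advected}(2) and (3), the terms (R2) and (R3) are products of two elements of $\cA$. Every term has at least two factors of size $\ve$. Lemma \ref{advected}(1) gives \eqref{force}.

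By Lemma \ref{elliptic}(2), $\dot S$ is $O(\ve)$ from $\sH$ to $L^2$ and from $\sV$ to $H^1$. Also $\na S$ maps $\sV$ into $L^4$, and $\|b\|_{L^\infty}+\|\dot b\|_{L^4}\lesssim\ve$. Differentiating \eqref{defS} and \eqref{defG} now gives the bounds for $\dot M$, $\dot G$ and $\dot N$. The bound for $G(\chi,\chi)$ follows from \eqref{skew}.

The coefficients in \eqref{P2} are Lipschitz in time in $L^\infty$ and $C^\al$ in time in $H^{3/2}$, with constants $O(\ve)$. Together with
\[
\|g_1g_2\|_{H^{3/2}}\lesssim\|g_1\|_{L^\infty}\|g_2\|_{H^{3/2}}+\|g_1\|_{H^{3/2}}\|g_2\|_{L^\infty},
\]
this proves the claims for the part $\cP''(\eta)$ of $K$. For $\zeta\in H_*^{3/2}$ we have $S\zeta\in C^\al H^2$ and
\[
N(\zeta,\chi)=-\int\big((b\cdot\na b+b\dive b)\cdot\na S\zeta+b_ib_j\pa_i\pa_jS\zeta\big)\cdot S\chi.
\]
By Lemma \ref{advected}, $N$ is $O(\ve^2)$ in $C^\al\mathcal L(H_*^{3/2},\sH')$. This completes the bounds for $K$. The form $N$ is also $O(\ve^2)$ on $H_*^{1/2}\times H_*^{1/2}$, and interpolation gives \eqref{Nbound}.
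\end{proof}

\subsection{Dissipation at the contact points}
Extend $K$ and $f$ by their endpoint values outside $[0,T]$. For $0<h\le1$, let $K^h$ and $f^h$ be their convolutions in time with a nonnegative mollifier of width $h$. Then $K^h$ has the same bounds as $K$. In particular, $K^h:\sD\to\sF$ is an isomorphism. By \eqref{tame},
\begin{equation}\label{Kh}
\|(K^h-K)\zeta\|_{\sF}+h\|\dot K^h\zeta\|_{\sF}\lesssim\ve\big(h\|\zeta\|_{\sD}+h^\al\|\zeta\|_{\sZ}\big).
\end{equation}
We consider the equation
\begin{equation}\label{Lh}
M\zeta_{tt}+(G+B)\zeta_t+K^h\zeta=g,\qquad g\in L^\infty\sF.
\end{equation}
A solution is \emph{strong} if $(\zeta,\zeta_t,\zeta_{tt})\in L^\infty(\sD\times\sV\times\sH)$. Its energy and its dissipation are
\[
E(t)=M(\zeta_t,\zeta_t)+K^h(\zeta,\zeta)\simeq\|(\zeta,\zeta_t)\|_{\sE_0}^2,\qquad F(t)=B(\zeta_t,\zeta_t).
\]

\begin{thm}\label{lower}
Let $\zeta$ be a strong solution of \eqref{Lh} on $[0,T']\subset[0,T]$. Then for $0\le t'\le t\le T'$,
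\begin{equation}\label{energy}
E(t)+\int_{t'}^tF\le CE(t')+C_T\|g\|^2_{L^\infty\sF}.
\end{equation}
If in addition
\begin{equation}\label{H3}
\|\eta\|_{L^\infty H^3}\lesssim\ve,
\end{equation}
then
\begin{equation}\label{obs}
\int_0^{T'}E\le CE(0)+C_T\|g\|^2_{L^\infty\sF}+C\int_0^{T'}\big(\|\zeta\|_{L^2}^2+\|M\zeta_t\|_{L^2/\R}^2\big).
\end{equation}
The constants do not depend on $h$.
\end{thm}

\begin{proof}
Testing with $\zeta_t$ and using \eqref{H1} gives $E'+F\le(C\ve+T^{-1})E+C_T\|g\|_{\sF}^2$. Here the Dirac masses in $g$ are absorbed by the dissipation. As $\ve T\le1$, this proves \eqref{energy}.

For \eqref{obs}, call a function of $t$ \emph{negligible} if it is the time derivative of a function which is $O(E)$, plus a term which is bounded, for each $\delta_0>0$, by
\[
(\delta_0+C\ve)E+C_{\delta_0}\big(F+\|g\|_{\sF}^2+\|\zeta\|_{L^2}^2+\|M\zeta_t\|_{L^2/\R}^2\big).
\]
In view of \eqref{energy}, it suffices to bound $E$ by a negligible function. The squares of the endpoint values of $\zeta$ are negligible. Testing \eqref{Lh} with $\zeta$ therefore shows that $M(\zeta_t,\zeta_t)-K^h(\zeta,\zeta)$ is negligible. So we only need to bound $\int_I\zeta_x^2$.

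Let $\fa_*(x)=\fa(x,0,0)$ and $k(x)=\fa_*(x)^{1/3}(x-\frac12)$. We test \eqref{Lh} with
\[
L\zeta=(k\zeta)_x-[k\zeta]_0^1\in\sV.
\]

\noindent - \emph{The terms $K^h$, $B$ and $g$.} Apart from the mollified $N$, the form $K^h$ is \eqref{P2} with mollified coefficients, which we denote by the same letters. By \eqref{H3} they are bounded in $W^{1,\infty}(I)$, and $\|\fa-\fa_*\|_{W^{1,\infty}}\lesssim\ve$. The Dirac masses in \eqref{Lh} show that $|\zeta_x|\lesssim|\zeta_t|+|\zeta|+\|g\|_{\sF}$ at the endpoints. Hence $B(\zeta_t,L\zeta)$, $g(L\zeta)$ and the endpoint values of $\zeta_x^2$ are negligible. So is the contribution of $N$, by \eqref{Nbound}. Integrating by parts, we find that, up to negligible terms,
\[
K^h(\zeta,L\zeta)=\int_I\Big(\frac32\fa_*k'-\frac12\fa_*'k\Big)\zeta_x^2=\frac32\int_I\fa_*^{4/3}\zeta_x^2.
\]

\noindent - \emph{The term $M$.} Let $z=\na\varphi=S\zeta_t$, with $\int_I\varphi\,dx=0$. Up to negligible terms, $M(\zeta_{tt},L\zeta)$ equals
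\begin{equation}\label{Mterm}
-M(\zeta_t,L\zeta_t)=\int_Ik\varphi_x\zeta_t\,dx-[k\zeta_t\varphi]_0^1.
\end{equation}
Extend the field $k\pa_x$ from $\Ga_*$ to a smooth field on $\overline{\Om_*}$. We choose its normal derivative so that the Cauchy--Riemann equations hold on $\Ga_*$. Since $k(0)<0<k(1)$, the field points strictly out of the wall at the corners. After a cut-off, its normal component is nonnegative on the whole wetted wall. Let $\mathbf k$ be its image under $\Phi$. Rellich's identity for $\varphi\in H^2$ reads
\[
\int_Ik\varphi_x\zeta_t\,dx=\frac12\int_{\Ga_b}(\mathbf k\cdot n)|z|^2ds+\int\Big((z\cdot\na\mathbf k)\cdot z-\frac12\dive\mathbf k\,|z|^2\Big).
\]
By \eqref{H3}, $\Phi$ is $O(\ve)$-close to the identity in $W^{2,\infty}$. So the last integrand is bounded by $C(d+\ve)|z|^2$, where $d$ is the distance to $\Ga_t$. Testing the equation of $\varphi$ with $d\,\varphi$ gives
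\[
\int d\,|z|^2\le\|\varphi\|_{L^2(\Om_t)}\|z\|_{L^2}.
\]
Duality with the mixed problem of Lemma \ref{elliptic}(1) gives $\|\varphi\|_{L^2(\Om_t)}\lesssim\|\varphi\|_{L^2(I)}=\|M\zeta_t\|_{L^2/\R}$. Thus the interior integral is negligible.

The integral on the wall is nonnegative, and it controls $\varphi$ at the corners:
\[
|\varphi(p_i)|^2\lesssim\int_{\Ga_b}(\mathbf k\cdot n)|z|^2ds+E.
\]
By Young's inequality, it absorbs the endpoint term in \eqref{Mterm}, up to a negligible term. Therefore $M(\zeta_{tt},L\zeta)$ is bounded below by a negligible function.

\medskip
\noindent - \emph{The term $G$.} A direct bound loses half a derivative, so we exhibit a time derivative. Since $\curl z=0$, for $c\in W^{1,4}$ and $a\in L^4$ we have
\begin{equation}\label{grad}
\int(c\cdot\na z)\cdot a=\int\na(c\cdot z)\cdot a+O\big(\|\na c\|_{L^4}\|z\|_{L^2}\|a\|_{L^4}\big).
\end{equation}
Let $V=b\cdot\na x$ and $\mathbf t=\vartheta\,\pa_x\Phi$. Then $V=0$ on the wall, and $b=V\mathbf t$ on $\Ga_t$. By \eqref{grad} and \eqref{defS},
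\[
\tfrac12G(\zeta_t,L\zeta)=\int_IV\varphi_x\,L\zeta\,dx+O(\ve E).
\]
The function $\chi_0=L\zeta-k\zeta_x$ is bounded in $H^1(I)$ by $C\|\zeta\|_{\sV}$. It contributes
\[
\int_IV\chi_0\varphi_x\,dx=\int\na(\vartheta V\chi_0)\cdot\na^\perp\varphi=O(\ve E).
\]
To identify what remains, introduce the symmetric form
\[
\Theta(\zeta,\chi)=\int kV\,(\mathbf t\cdot\na S\zeta)\cdot(\mathbf t\cdot\na S\chi).
\]
As for $N$, both $\Theta$ and $\dot\Theta$ are $O(\ve)$ on $\sV\times\sV$. So $\Theta(\zeta_t,\zeta)$ is negligible. With $c=kV\mathbf t$ and $\xi=S\zeta$, Lemma \ref{tangent}(1) gives
\[
\Theta(\zeta_t,\zeta)=\int(c\cdot\na z)\cdot\big(\{\xi,\mathbf t\}+\na^\perp(\mathbf t\wedge\xi)\big).
\]
The field $c$ is tangent, and $\|\{\xi,\mathbf t\}\|_{H^1}\lesssim\|\zeta\|_{\sV}$. So the first part is $O(\ve E)$ after an integration by parts. In the second part we use \eqref{grad} and Green's formula. We have $c=0$ on the wall, while $c\cdot z=kV\varphi_x$ and $\mathbf t\wedge\xi=\zeta$ on $\Ga_t$. Hence
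\[
\Theta(\zeta_t,\zeta)=\int_IkV\varphi_x\zeta_x\,dx+O(\ve E)=\tfrac12G(\zeta_t,L\zeta)+O(\ve E).
\]
Thus $G(\zeta_t,L\zeta)$ is negligible. Adding the three contributions, we bound $\int_I\zeta_x^2$ by a negligible function.
\end{proof}

\section{Higher-order time-derivative energy estimates}

We now solve \eqref{model} for an unknown $\zeta$. The coefficients and the force are those determined by the given pair $(\eta,\om_0)$.

\begin{thm}\label{higher}
Let $(\zeta_0,\zeta_1)\in\sE_\al$, and set $\fm=\|(\zeta_0,\zeta_1)\|_{\sE_\al}+C_T\|f\|_{C^\al\sH'}$ with $C_T$ large enough. Then \eqref{model} has a solution with data $(\zeta_0,\zeta_1)$ such that
\begin{equation}\label{holder}
\Big\|\int_0^t\zeta\,\Big\|_{\Sigma_T}\le C_T\fm.
\end{equation}
If \eqref{H3} holds, this solution also satisfies
\begin{equation}\label{contract}
\|(\zeta,\zeta_t)(T)\|_{\sE_\al}\le CT^{-\al/2}\fm+C_T\|(\zeta,\zeta_t)(T)\|_{\sE_0}.
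\end{equation}
\end{thm}

The proof occupies this section. We compare regularized problems at the dyadic scales $h=1,\frac12,\frac14,\dots$, in the manner of Bona and Smith \cite{BS}.

\subsection{The regularized problems}
Choose $(\zeta_0^h,\zeta_1^h)\in\sE_1$, independently of $\eta$, such that
\begin{equation}\label{data}
\|(\zeta_0-\zeta_0^h,\zeta_1-\zeta_1^h)\|_{\sE_0}+h\|(\zeta_0^h,\zeta_1^h)\|_{\sE_1}\lesssim h^\al\fm.
\end{equation}
We modify $\zeta_1^h$ so that the compatibility condition
\begin{equation}\label{compat}
K^h(0)\zeta_0^h+B\zeta_1^h\in\sH'
\end{equation}
holds. For this we use the inequalities
\begin{equation}\label{interp}
\|\chi\|_{\sZ}\lesssim\|\chi\|_{\sV}^{1-\lambda}\|\chi\|_{\sD}^\lambda,\qquad\|\chi\|_{L^\infty}\lesssim\|\chi\|_{\sH}^{1/3}\|\chi\|_{\sV}^{2/3}.
\end{equation}
Summing over the differences at successive scales gives $\|\zeta_0^h\|_{\sZ}\lesssim\fm$ and $\|\zeta_1^h\|_{L^\infty}\lesssim h^{\al-2/3}\fm$. So the Dirac masses to be cancelled in \eqref{compat} are $O(h^{\al-2/3}\fm)$.

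Fix $\varsigma\in C_c^\infty([0,1))$ with $\varsigma(0)=1$ and zero integral. The function $\varsigma(x/h^{2/3})$ is $O(h^{2/3})$ in $\sH$, by the scale invariance of the $H^{1/2}$ seminorm, and it is $O(h^{-1/3})$ in $\sV$. We add to $\zeta_1^h$ suitable multiples of this function and of its reflection. Since $\beta_c>0$, this gives \eqref{compat}, and it preserves \eqref{data}.

We claim that \eqref{Lh}, with $g=f^h$ and these data, has a strong solution $\zeta^h$. Use Galerkin's method in subspaces of $\sV$ which contain the data. By \eqref{compat}, the approximate solutions satisfy $\|\zeta_{tt}(0)\|_{\sH}\lesssim h^{\al-1}\fm$. Differentiate the approximate equation in time and test with $\zeta_{tt}$. By \eqref{H1}, and since $K^h$ and $f^h$ are smooth in time, the quantity
\[
E_1=M(\zeta_{tt},\zeta_{tt})+K^h(\zeta_t,\zeta_t)+2\dot K^h(\zeta,\zeta_t)+\|\zeta\|_{\sV}^2\simeq\|(\zeta_t,\zeta_{tt})\|_{\sE_0}^2+\|\zeta\|_{\sV}^2
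\]
satisfies $E_1'\le C_h(1+E_1)$, uniformly in the dimension. A weak limit $\zeta^h$ solves the equation, and
\begin{equation}\label{start}
\lim_{\tau\to0}\|(\zeta^h_t,\zeta^h_{tt})\|_{L^\infty(0,\tau;\sE_0)}\lesssim h^{\al-1}\fm.
\end{equation}
Since $K^h:\sD\to\sF$ is an isomorphism,
\begin{equation}\label{ellD}
\|\zeta^h\|_{\sD}\lesssim\|(\zeta_t^h,\zeta_{tt}^h)\|_{\sE_0}+\|f^h\|_{\sH'}.
\end{equation}
So $\zeta^h$ is strong. It is unique by \eqref{energy}.

\subsection{Uniform bounds}
Define
\[
\mathfrak n_h=\|(\zeta^h,\zeta_t^h,\zeta_{tt}^h)\|_{L^\infty(\sD\times\sV\times\sH)},\qquad\mathfrak z_h=\|\zeta^h\|_{L^\infty\sZ},\qquad\mathfrak d_h=\|(\zeta^{h/2}-\zeta^h,\zeta^{h/2}_t-\zeta^h_t)\|_{L^\infty\sE_0}.
\]
The difference quotient $\tau^{-1}(\zeta^h(\cdot+\tau)-\zeta^h)$ is a strong solution of \eqref{Lh} on $[0,T-\tau]$. By \eqref{H1} and \eqref{Kh}, its right side $g$ satisfies
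\begin{equation}\label{gquot}
\|g\|_{L^\infty\sF}\lesssim h^{\al-1}\big(\|f\|_{C^\al\sH'}+\ve\mathfrak z_h\big)+\ve\mathfrak n_h.
\end{equation}
We apply \eqref{energy}, let $\tau\to0$, and use \eqref{start} and \eqref{ellD}. For small $\ve$ this gives
\[
\mathfrak n_h\le Ch^{\al-1}(\fm+C_T\ve\mathfrak z_h).
\]
The difference $\zeta^{h/2}-\zeta^h$ solves \eqref{Lh} at scale $h/2$, with right side $f^{h/2}-f^h-(K^{h/2}-K^h)\zeta^h$. So \eqref{Kh}, \eqref{energy} and \eqref{data} give
\[
\mathfrak d_h\le Ch^\al(\fm+C_T\ve\mathfrak z_h).
\]
Finally, $\mathfrak z_1\lesssim\mathfrak n_1$, and by \eqref{interp}
\[
\mathfrak z_{h/2}\le\mathfrak z_h+Ch^{\al-\lambda}\big(\fm+C_T\ve(\mathfrak z_h+\mathfrak z_{h/2})\big).
\]
Since $\lambda<\al$, we can sum over the dyadic scales down to any fixed one and absorb the terms containing $\ve$. We obtain
\begin{equation}\label{unif}
\mathfrak z_h\lesssim\fm,\qquad\mathfrak n_h\lesssim h^{\al-1}\fm,\qquad\mathfrak d_h\lesssim h^\al\fm.
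\end{equation}
Therefore $\zeta^h$ converges to a solution $\zeta$ of \eqref{model} with the given data, and
\begin{equation}\label{conv}
\|(\zeta-\zeta^h,\zeta_t-\zeta_t^h)\|_{L^\infty\sE_0}\lesssim h^\al\fm.
\end{equation}
Choosing $h\simeq|t-t'|$ in \eqref{unif} and \eqref{conv}, we get $\|(\zeta,\zeta_t)\|_{C^\al\sE_0}\lesssim\fm$.

\subsection{Proof of Theorem \ref{higher}}
To obtain \eqref{holder}, it remains to show that
\begin{equation}\label{Dreg}
\Big\|\int_{t'}^t\zeta\,\Big\|_{\sD}\lesssim h^\al\fm,\qquad h=t-t'\in(0,1].
\end{equation}
We use Young's subdivision argument \cite{Yo}. Let $\Xi(t',t)=K(t')^{-1}\int_{t'}^tK\zeta$. Clearly $\|\Xi\|_{\sV}\lesssim h\fm$. The equation gives
\[
\int_{t'}^tK\zeta=-\big[M\zeta_t+(G+B)\zeta\big]_{t'}^t+\int_{t'}^t\big(f+\dot M\zeta_t+\dot G\zeta\big),
\]
so $\|\Xi\|_{\sD}\lesssim h^\al\fm$. By \eqref{interp}, $\|\Xi\|_{\sZ}\lesssim h^{1-\lambda}\fm$. If $t''$ is the midpoint of $[t',t]$, then
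\[
\Xi(t',t'')+\Xi(t'',t)-\Xi(t',t)=K(t')^{-1}\big(K(t')-K(t'')\big)\Xi(t'',t).
\]
By \eqref{tame}, this is $O(h^{1+\al-\lambda}\fm)$ in $\sD$. The exponent exceeds $1$. So the sums of $\Xi$ over the dyadic partitions of $[t',t]$ converge in $\sD$, and their limit is $O(h^\al\fm)$. In $\sV$ these sums converge to $\int_{t'}^t\zeta$. This proves \eqref{Dreg}.

Now assume \eqref{H3}. We apply \eqref{obs} to the difference quotients of $\zeta^h$, and we average \eqref{energy} over $t'\in[0,T/2]$. By \eqref{gquot} and \eqref{unif}, we may assume that $C_T\|g\|_{L^\infty\sF}^2\le T^{-1}h^{2\al-2}\fm^2$. For this we take the constant in the definition of $\fm$ large, and then $\ve$ small. Letting $\tau\to0$, we find for almost every $t\ge T/2$ that
\[
\|(\zeta_t^h,\zeta_{tt}^h)(t)\|_{\sE_0}\lesssim T^{-1/2}h^{\al-1}\fm+\|\zeta_t^h\|_{L^\infty L^2}+\|M\zeta_{tt}^h\|_{L^\infty(L^2/\R)}.
\]
The component of the equation in $\sH'$ gives
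\[
\|M\zeta^h_{tt}\|_{L^2/\R}\lesssim\|\zeta^h\|_{H^2}+\ve\mathfrak n_h+\|f\|_{L^\infty\sH'}.
\]
Interpolation between $\sE_0$ and $\sE_1$ gives $\|\zeta^h\|_{H^2}+\|\zeta_t^h\|_{L^2}\lesssim h^{2(\al-1)/3}\fm$. Hence all these terms are $O(T^{-1/2}h^{\al-1}\fm)$ when $h$ is below some $h_T>0$. By \eqref{ellD} and weak continuity in time,
\[
\|(\zeta^h,\zeta_t^h)(T)\|_{\sE_1}\lesssim T^{-1/2}h^{\al-1}\fm\qquad(h\le h_T).
\]
Given $h'\le h_T$, choose a dyadic $h\simeq T^{-1/2}h'$ with $h\le h_T$. Together with \eqref{conv}, we get
\[
\|(\zeta-\zeta^h,\zeta_t-\zeta_t^h)(T)\|_{\sE_0}+h'\|(\zeta^h,\zeta_t^h)(T)\|_{\sE_1}\lesssim h^\al\fm\lesssim T^{-\al/2}(h')^\al\fm.
\]
The scales $h'>h_T$ in the norm of $\sE_\al$ contribute at most $h_T^{-\al}\|(\zeta,\zeta_t)(T)\|_{\sE_0}$. This proves \eqref{contract}. \qed

\section{Well-posedness of system (WW)}

\subsection{The precise form of the main theorem}
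The data are a surface $\eta_0$, a flux $\eta_1$ and a vorticity $\om_0$ on $\Om_{\eta_0}$. They determine the initial velocity by \eqref{BS}. A \emph{solution on $[0,T]$} consists of $\eta\in\Sigma_T$, a velocity $u\in C([0,T];L^2)$ with bounded vorticity, and a pressure $P\in L^\infty H^1$, which satisfy (WW) with $\Om_t=\Om_{\eta(t)}$. By Section 3, for small $\eta$ this means that $u$ is the flow of Lemma \ref{flow} and that \eqref{surface} holds. We write
\[
\cD(t)=\|\eta(t)\|_{B^s}+\|\eta_t(t)\|_{B^{s-3/2}},\qquad\nu=\|\om_0\|_{L^p(\Om_{\eta_0})}.
\]

\begin{thm}\label{main}
Let $\sigma,\beta_c>0$ and $\theta_s\in(0,\pi/2)$, and let $\Om_*$ be an equilibrium satisfying \eqref{stable}. Let $3<s<13/4$ and $p=12/(13-4s)$. There are $\epsilon_0,C>0$ with the following property. Suppose that
\[
(\eta_0,\eta_1,\om_0)\in B_*^s\times B_*^{s-3/2}\times L^\infty,\qquad\epsilon:=\cD(0)+\nu\le\epsilon_0,
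\]
and that \eqref{contact} holds at $t=0$. Then {\rm(WW)} has a unique solution with these data on every interval $[0,T]$. It satisfies
\begin{equation}\label{global}
\sup_{t\ge0}\Big(\cD(t)+\|u(t)\|_{W^{1,p}(\Om_t)}\Big)+\sum_{i=l,r}\|\theta_i-\theta_s\|_{L^2(0,\infty)}\le C\epsilon,
\end{equation}
and $\theta_i(t)\to\theta_s$ as $t\to\infty$. The vorticity is transported by an area-preserving flow. For data with uniformly bounded vorticity, $(\eta,U)\in C([0,T];H^1\times L^2)$ depends H\"older continuously on its initial value in $H^1\times L^2$.
\end{thm}

We first relate $\cD$ to the norm of $(\eta_t,\eta_{tt})$.

\begin{lem}\label{datalem}
Let $\eta\in\sD$, $\eta_1\in B_*^{s-3/2}$ and $\om\in L^p$ be small, with $\|\om\|_{L^p}=\nu$. Consider the equation
\begin{equation}\label{fixed}
M\eta_2+\pi|_{\Ga_\eta}+\cP'(\eta)+B\eta_1=0.
\end{equation}
If \eqref{contact} holds, it has a unique solution $\eta_2\in\sH$. This solution belongs to $B^{s-3}$ if and only if $\eta\in B^s$. Moreover, with $e=(\|\eta_1\|_{\sZ}+\nu)^2$,
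\[
\|\eta_2\|_{\sH}\lesssim\|\eta\|_{\sD}+e,\qquad\|\eta_2\|_{B^{s-3}}\lesssim\|\eta\|_{B^s}+e,\qquad\|\eta\|_{B^s}\lesssim\|(\eta_1,\eta_2)\|_{\sE_\al}+e.
\]
\end{lem}

\begin{proof}
The Dirac masses in \eqref{fixed} cancel by \eqref{contact}. What remains has the form
\[
M\eta_2+\pi|_{\Ga_\eta}=\fa(x,\eta,\eta_x)\,\eta_{xx}+\fa_3(x,\eta,\eta_x)+\text{const},
\]
where $\fa_3$ is smooth and $\fa_3(x,0,0)=0$. By \eqref{pi}, $\pi|_{\Ga_\eta}$ is $O(e)$ in $H^{3/2}/\R$. The functions $\fa$, $1/\fa$ and $\fa_3$ belong to $H^{3/2}$, which is contained in $B^{s-2}$ and multiplies it. So Lemma \ref{elliptic}(3) gives $\eta_2$ and the first two bounds.

Since $\cP''(0):\sD\to\sF$ is invertible, we have $\|\eta\|_{\sD}\lesssim\|\cP'(\eta)\|_{\sF}\lesssim\|(\eta_1,\eta_2)\|_{\sE_0}+e$. This also controls the constant in the equation. Solving for $\eta_{xx}$ gives the last bound.
\end{proof}

\subsection{Existence on a long interval}

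\begin{prop}\label{step}
For every $T\ge2$ there is $\epsilon_T>0$ with the following property. For data as in Theorem \ref{main} with $\cD(0)+\nu\le\epsilon_T$, there is a solution on $[0,T]$ such that
\begin{align}
\|\eta\|_{\Sigma_T}+\sup_{[0,T]}\cD&\le C_T\big(\cD(0)+\nu^2\big),\label{step1}\\
\cD(T)&\le CT^{-\al/2}\cD(0)+C_T\big(\cD(0)^2+\nu^2+\|(\eta,\eta_t)(T)\|_{\sE_0}\big).\label{step2}
\end{align}
\end{prop}

\begin{proof}
Define $\eta_2$ by \eqref{fixed} at the initial data. Then $\|(\eta_1,\eta_2)\|_{\sE_\al}\lesssim\cD(0)+\nu^2$. We regard $\om_0$ as a fixed function on $\Om_*$. The ball $\mathscr B=\{\|\eta\|_{\Sigma_T}\le\varrho\}$ is convex, and it is compact in $C([0,T];\sV)$. For $\eta\in\mathscr B$, let $\zeta$ be the solution constructed in Section 5 with data $(\eta_1,\eta_2)$, and set
\[
\mathcal T\eta=\eta_0+\int_0^t\zeta.
\]
By \eqref{force} and \eqref{holder}, $\|\mathcal T\eta\|_{\Sigma_T}\le C_T(\cD(0)+\nu^2+\varrho^2)$. We take $\varrho=2C_T(\cD(0)+\nu^2)$. Then $\mathcal T$ maps $\mathscr B$ into itself if $\epsilon_T$ is small.

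We check that $\mathcal T$ is continuous. Let $\eta^n\to\eta$ in $\mathscr B$. By interpolation, the convergence holds in $C^1\sZ\cap C^2L^2$. By Lemma \ref{flow} and Osgood's lemma, $U^n\to U$ in $C([0,T];L^2)$. So the velocities converge uniformly, and weakly in $W^{1,p}$. By Lemma \ref{elliptic}(2), the forms $M$ and $\dot M$ on $\sH\times\sH$, $G$ on $\sH\times\sV$ and $K$ on $\sV\times\sV$ converge uniformly in time, and $\cN^n(\chi)\to\cN(\chi)$. Then \eqref{key} shows that $f^n\to f$ as distributions. By \eqref{force}, it follows that $f^n(\chi)\to f(\chi)$ uniformly in time.

For fixed $h$, the regularized data converge, and the strong solutions are bounded and unique. So they converge weakly. Since \eqref{conv} is uniform in $n$, we have $\mathcal T\eta^n\to\mathcal T\eta$ weakly, and hence in the compact set $\mathscr B$.

Schauder's theorem gives a fixed point $\eta$. It satisfies $\eta_t=\zeta$ and $(\eta,\eta_t,\eta_{tt})(0)=(\eta_0,\eta_1,\eta_2)$. By \eqref{key}, the left side of \eqref{surface} is constant in time. It is continuous in $\sV'$, and it vanishes at $t=0$ by the choice of $\eta_2$. So we have a solution of (WW).

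Lemma \ref{datalem} and \eqref{trace} give $\sup\cD\lesssim\|\eta\|_{\Sigma_T}+\nu^2$. This proves \eqref{step1}, and also \eqref{H3}. We may therefore use \eqref{contract}. Combining it with \eqref{force} and Lemma \ref{datalem}, we get
\[
\cD(T)\le CT^{-\al/2}\cD(0)+C_T\big(\cD(0)^2+\nu^2+\|(\eta,\eta_t)(T)\|_{\sE_1}\big).
\]
For every $\delta_0>0$ we have $\|(\eta,\eta_t)\|_{\sE_1}\le\delta_0\cD+C_{\delta_0}\|(\eta,\eta_t)\|_{\sE_0}$. This gives \eqref{step2}.
\end{proof}

\subsection{Uniform estimates for all time}
Fix $T$ so that $CT^{-\al/2}\le1/4$ in \eqref{step2}. From now on $C$ may depend on this $T$. We decrease $\epsilon_T$ so that $C_T\epsilon_T\le1/4$, and we apply Proposition \ref{step} on the successive intervals $[jT,(j+1)T]$. The number $\nu$ is conserved. The pieces fit together in $\Sigma_{jT}$, because \eqref{surface} determines $\eta_{tt}$ at the junctions.

As long as the construction continues, \eqref{phys} gives
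\[
\ell:=\sup_t\|(\eta,\eta_t)(t)\|_{\sE_0}\le C\epsilon,
\]
and \eqref{step2} gives
\[
\cD((j+1)T)\le\tfrac12\cD(jT)+C(\nu^2+\ell).
\]
By induction, $\cD(jT)+\nu\le C\epsilon\le\epsilon_T$ for all $j$, provided $\epsilon_0$ is small. So the solution is global, and by \eqref{step1}
\begin{equation}\label{refined}
\sup_{t\ge0}\cD(t)\le C\big(\cD(0)+\nu^2+\ell\big).
\end{equation}
The bound for $u$ in \eqref{global} follows from \eqref{BS}. The bound for the angles follows from \eqref{contact} and \eqref{phys}. The endpoint values of $\eta_t$ are square integrable and uniformly H\"older continuous in time. So they tend to zero, and $\theta_i(t)\to\theta_s$.

\subsection{Uniqueness and continuous dependence}
Consider two solutions whose states $(\eta^i,\eta_t^i,\eta_{tt}^i,U^i)$, $i=0,1$, are small on a time interval. Let $\zeta=\eta^1-\eta^0$. Constants may now depend on the $L^\infty$ norms of the vorticities. We join the two states by a segment, and we integrate \eqref{linN} along it. By \eqref{surface},
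\[
\bar M\zeta_{tt}+(\bar G+B)\zeta_t+\bar K\zeta=\bar f.
\]
Here the bars denote the averages over the segment of $M$, $G$, $K$ and of the functional $\chi\mapsto-\int R\cdot S\chi$.

The proofs of Lemma \ref{accel}, of \eqref{H1} and of the coercivity used only the size of the state and of $U_t$ in $L^4$. So \eqref{H1} and the coercivity hold for the averaged forms. Along the segment we have $\|\na u\|_{L^q}\le Cq$, the field $r$ is bounded, and $\|r\|_{L^2}\lesssim\|U^1-U^0\|_{L^2}$. Hence \eqref{Rbound} gives, for all $q\ge4$,
\[
\|\bar f\|_{\sH'}\le C\|(\zeta,\zeta_t)\|_{\sE_0}+Cq\|U^1-U^0\|_{L^2}^{1-2/q}.
\]
Since $(\zeta,\zeta_t,\zeta_{tt})$ is bounded in $\sD\times\sV\times\sH$, we can test with $\zeta_t$. Set
\[
\mathcal Y=\bar M(\zeta_t,\zeta_t)+\bar K(\zeta,\zeta)+\|\na_*\Upsilon\|_{L^2}^2.
\]
By \eqref{diffU} and the identity $J\om=\curl_*(A^{-1}U)$, we have $\mathcal Y\simeq\|\zeta\|_{\sV}^2+\|U^1-U^0\|_{L^2}^2$. Using \eqref{diffom}, we obtain
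\[
\mathcal Y'\le Cq\,\mathcal Y^{1-1/q}\qquad\text{for all }q\ge4.
\]
For small $\mathcal Y$ we take $q=\log(1/\mathcal Y)$, and we get $\mathcal Y(t)\le\mathcal Y(0)^{\exp(-Ct)}$. This proves the continuous dependence, and the uniqueness among small solutions.

Finally, consider any solution with the given data. Its $(\eta,\eta_t,\eta_{tt})$ is continuous in $\sD\times\sZ\times L^2$, and the $L^p$ norm of its vorticity is conserved. So its state is small shortly after any time at which it agrees with the solution constructed above. By connectedness, the two solutions agree. The proof of Theorem \ref{main} is complete. Theorem \ref{thm1} follows by taking $s$ close to $3$. \qed

\subsection{Proof of Theorem \ref{thm2}}
(1) The surfaces are uniformly of class $C^{2,1/2}$. Let $\Delta\psi=g\in C^{0,\gamma}$ in $\Om_t$, with $\psi=0$ on the boundary, and let $\gamma'=\min(\gamma,1/2)$. We rescale the dyadic regions of $\Om_t$ as in Lemma \ref{yudlem}. On each rescaled region, that proof bounds $\na^2\psi$ by $Cq\|g\|_{L^\infty}$ in $L^q$. The first bound in \eqref{yud} and the local Schauder estimates bound it by $C\|g\|_{C^{0,\gamma}}$ in $C^{0,\gamma'}$. Averaging over discs of radius $h\le1$, we get
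\[
\|\na^2\psi\|_{L^\infty}\le C_\gamma\big(h^{\gamma'}\|g\|_{C^{0,\gamma}}+qh^{-2/q}\|g\|_{L^\infty}\big).
\]
Optimizing in $h$ and $q$ gives
\begin{equation}\label{log}
\|\na^2\psi\|_{L^\infty}\le C_\gamma\|g\|_{L^\infty}\log\big(2+\|g\|_{C^{0,\gamma}}/\|g\|_{L^\infty}\big).
\end{equation}
This controls $\na w$. The stream function of $v$ has the same boundary values as $\vartheta(y)\int_0^x\eta_t$, and $\eta_t\in C^{1,s-3}$. Applying \eqref{log} to their difference gives
\begin{equation}\label{lipv}
\|\na v\|_{L^\infty}\lesssim\cD(t).
\end{equation}
The flow of a log-Lipschitz field is H\"older continuous. So on each bounded time interval, $\om$ is H\"older continuous with some positive exponent, and $u$ is Lipschitz by \eqref{log}. It follows that
\[
\|\om(t)\|_{C^{0,\gamma}}\le C\|\om_0\|_{C^{0,\gamma}}\exp\Big(C\int_0^t\|\na u\|_{L^\infty}\Big).
\]
We conclude by \eqref{log}, \eqref{lipv} and Gronwall's lemma.

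\medskip
(2) We use the compression of particles along the wall, a mechanism which goes back to Yudovich, see \cite{Yu2}. Take $\eta_0=\eta_1=0$, so that \eqref{contact} holds. Let $\om_0=\epsilon\tilde\om$, where $\tilde\om$ is smooth, $|\tilde\om-1|\le\epsilon$, and $\tilde\om$ is not constant on the wetted wall.

By \eqref{global}, $\|\eta\|_{\sD}\lesssim\epsilon$. Also $|\om-\epsilon|\le\epsilon^2$ for all time. Hence $\int|w|^2=c_*\epsilon^2+O(\epsilon^3)$, where $c_*$ depends only on $\Om_*$. Now \eqref{phys} gives $\ell\lesssim\epsilon^{3/2}$, and \eqref{refined} gives $\sup\cD\lesssim\epsilon^{3/2}$. The field $v-W$ is tangent, so it vanishes at the corners. By \eqref{lipv},
\[
|v-W|\lesssim\epsilon^{3/2}\rho,
\]
where $\rho$ is the distance to the corners.

Each point of the wetted wall is touched by a disc contained in $\Om_t$, with some centre $X_0$ and radius $\rho_0\simeq\rho$. Since $\psi\le0$ and $\Delta\psi\ge\epsilon/2$, we have $\psi\le\frac\epsilon8(|X-X_0|^2-\rho_0^2)$ in this disc. Therefore $\pa_n\psi\ge c\epsilon\rho$ on the wall.

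For small $\epsilon$, the field $b=w+(v-W)$ thus has a fixed direction along the wall, and $|b|\ge c\epsilon\rho$ there for all time. So all particles on the open wetted wall approach the same corner at an exponential rate. Choose two of them with different values of the vorticity. Their distance is at most $Ce^{-c\epsilon t}$, and hence $\|\om(t)\|_{C^{0,\gamma}}\ge c'e^{c\gamma\epsilon t}$ for some $c'>0$. \qed

\end{document}
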